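\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Regularization of the density of states by noise]
{Regularization by noise of the density of states of quasi-periodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity of the integrated density of states and of the
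Lyapunov exponent for one-frequency Schr\"odinger operators with a typical
H\"older sampling function. For almost every frequency, every $\gamma\in(0,1)$
and a prevalent $f\in C^\gamma(\TT)$, both have H\"older exponent exactly
$\frac{1+\gamma}{2\gamma}$. This exponent exceeds one, so the spectrum is the
closure of its interior and Cantor spectrum is exceptional. For Lipschitz $f$
the integrated density of states is never everywhere differentiable, while for a
prevalent continuous $f$ it is smooth. The proofs treat the density of states as
an occupation measure and adapt the local non-determinism method of
Harang--Perkowski.
\end{abstract}

\maketitle

\section{Introduction and main results}

Cantor spectrum is the best known feature of Schr\"odinger operators with one
quasi-periodic frequency, and it has been expected to be the typical behavior
since the early 1980s \cite{Sim}. Let $\TT=\RR/\ZZ$, let $\alpha$ be irrational
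and let $f:\TT\to\RR$ be continuous. On $\ell^2(\ZZ)$, with its standard basis
$(e_n)$, consider
\begin{equation}\label{eq:H}
(H^f_\theta\psi)(n)=\psi(n+1)+\psi(n-1)+f(\theta+n\alpha)\psi(n),\qquad\theta\in\TT.
\end{equation}
The spectrum $\Sigma_f$ does not depend on $\theta$. It is the support of the
density of states measure $\nu_f$, which is defined by
\begin{equation}\label{eq:dos}
\int\Phi\,d\nu_f=\int_\TT\langle e_0,\Phi(H^f_\theta)e_0\rangle\,d\theta .
\end{equation}
The integrated density of states is $N_f(E)=\nu_f((-\infty,E])$, and the
Lyapunov exponent is given by the Thouless formula
$L_f(E)=\int\log|E-x|\,\nu_f(dx)$.

For analytic $f$ the expectation has been confirmed in many cases: for the almost
Mathieu operator \cite{AJ}, for operators of type~I \cite{GJY}, and in the regime
$L_f>0$, first for almost every frequency \cite{GS11} and recently for every
Diophantine one \cite{HSY}. In that regime $N_f$ is H\"older continuous
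\cite{GS01}. At the other end of the scale, Avila, Bochi and Damanik \cite{ABD}
proved that $\Sigma_f$ is a Cantor set for Baire generic $f\in C(\TT)$. H\"older
functions of Weierstrass type with Cantor spectrum appear in \cite{WY}.

There are also results in the opposite direction. Damanik and Fillman \cite{DF}
found limit-periodic potentials with a Lipschitz integrated density of states,
and noted that the best exponent known before for almost periodic potentials was
$\frac12$. The work closest to ours is that of Avila and Damanik \cite{AD}. For
very general base dynamics they obtain a dense set of continuous sampling
functions for which $N_f$ is smooth, $L_f$ is smooth and positive, and $\Sigma_f$
has finitely many gaps.

Thus both behaviors are dense in $C(\TT)$, and two questions remain. Which of
them is typical in the sense of measure? And what happens between continuous and
Lipschitz sampling functions? To the best of our knowledge both were open, and no
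H\"older continuous $f$ was known for which $N_f$ is continuously differentiable.

\medskip

In this article we answer these questions with an idea from regularization by
noise. If the hopping terms are deleted from \eqref{eq:H}, then $\nu_f$ becomes
the occupation measure of the path $f$. Harang and Perkowski \cite{HP}, building
on \cite{Ber,CG}, show that a locally non-deterministic Gaussian path of index
$\gamma$ has an occupation density in $H^s$ for $s<\frac1{2\gamma}-\frac12$, and
that there are continuous paths whose occupation density is smooth. They work
with the Fourier transform of the occupation measure. Its conditional expectation
is small because of the fresh randomness in the path, and the remaining
fluctuations cancel like a martingale.

In our setting the Fourier transform is
\begin{equation}\label{eq:fourier}
\widehat\nu_f(t)=\int_\TT a^f_\theta(t)\,d\theta,\qquad
a^f_\theta(t):=\langle e_0,e^{itH^f_\theta}e_0\rangle .
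\end{equation}
Up to a negligible error, $a^f_\theta(t)$ depends on $f$ only along an orbit
segment of length $O(|t|)$. If the potential is raised by a constant $c$ on that
segment, then $a_\theta^f(t)$ is multiplied by $e^{itc}$. We therefore add to $f$
a noise which is non-deterministic \emph{along whole orbit segments}. The price
is a longer range of dependence in $\theta$. A local Wegner estimate compensates
for this, and we recover the exponent of \cite{HP}.

No property of $f$ beyond continuity is used in this argument, so it yields
statements about almost every $f$ in the sense of \cite{HSYo}.

\begin{defn}\label{def:prev}
A subset of a Banach space is \emph{prevalent} if it contains a Borel set
$\mathcal A$ with the following property: there is a random element $w$ with
compactly supported law such that $\PP(f+w\in\mathcal A)=1$ for every $f$.
\end{defn}

Prevalent sets are dense, and countable intersections of prevalent sets are
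prevalent \cite{HSYo}. Write $\|x\|_\TT$ for the distance from $x$ to $\ZZ$. We
say that $\alpha$ is of \emph{Roth type} if for every $\tau>1$ there is $c>0$
with $\|n\alpha\|_\TT\ge c|n|^{-\tau}$ for all $n\neq0$. Almost every number and
every algebraic irrational is of Roth type. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\alpha$ be of Roth type, let $\gamma\in(0,1)$ and put
$r_*=\frac{1+\gamma}{2\gamma}$. A prevalent $f\in C^\gamma(\TT)$ has these
properties:
\begin{enumerate}
\item[(i)] $N_f$ and $L_f$ belong to $C^r_{\rm loc}(\RR)$ for every $r<r_*$.
\item[(ii)] Neither $N_f$ nor $L_f$ belongs to $C^r_{\rm loc}(\RR)$ for any
$r>r_*$.
\item[(iii)] $\Sigma_f$ is the closure of its interior. In particular it is not a
Cantor set.
\end{enumerate}
\end{thm}

Without any arithmetic condition we prove the next theorem. Together with
\cite{ABD}, its first part shows that category and measure give opposite answers
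in $C(\TT)$.

\begin{thm}\label{thm:all}
Let $\alpha$ be irrational.
\begin{enumerate}
\item[(a)] For a prevalent $f\in C(\TT)$, the functions $N_f$ and $L_f$ are
$C^\infty$ and $\Sigma_f$ is the closure of its interior.
\item[(b)] For $\gamma\in(0,1)$ and a prevalent $f\in C^\gamma(\TT)$, property
{\rm(ii)} holds, and property {\rm(i)} holds for $r<r_*-1$. If $\gamma<\frac13$,
then {\rm(iii)} holds as well.
\end{enumerate}
\end{thm}

The differentiability of $N_f$ stops exactly at $\gamma=1$.

\begin{prop}\label{prop:lip}
If $\alpha$ is irrational and $f$ is Lipschitz, then $N_f$ is not differentiable
at $\max\Sigma_f$.
\end{prop}

\begin{rem}
We do not decide the endpoint $r=r_*$, nor the exact exponent for frequencies
that are not of Roth type. In contrast to \cite{AD}, we make no claim about the
number of gaps or about the positivity of $L_f$.
\end{rem}

\begin{rem}
Sampling functions given by random hierarchical series were used to prove
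localization by Chulaevsky \cite{Chu} and by Damanik and Gorodetski \cite{DG}.
Perturbations adapted to towers are classical in the $C^0$ theory, see
\cite{ABD}. The passage from regularization by noise to prevalence follows
Galeati and Gubinelli \cite{GG}.
\end{rem}

The paper is organized in the following way.
\begin{itemize}
\item Section~\ref{sec:ess} collects the facts that we need on the density of
states, on Besov spaces and on independent random variables.
\item In Section~\ref{sec:reg} we define local non-determinism along orbits and
show that it regularizes the density of states.
\item In Section~\ref{sec:fields} we construct H\"older continuous and continuous
fields with this property.
\item Section~\ref{sec:lower} contains a second random perturbation, which shows
that $r_*$ cannot be exceeded.
\item In Section~\ref{sec:proofs} we deduce the results stated above.
\end{itemize}

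\section{Essentials of the density of states and Besov spaces}\label{sec:ess}

\subsection{The density of states}

We use the following standard facts, for which we refer to \cite{AS,CS,Dam}. The
measure $\nu_f$ has no atoms and its support is $\Sigma_f$. For every $\theta$ it
is the weak limit of the normalized eigenvalue counting measures of the
restrictions of $H^f_\theta$ to $[0,R)$, as $R\to\infty$. The Thouless formula
holds for every real $E$.

Let $\mu^f_\theta$ be the spectral measure of $e_0$ for $H^f_\theta$. The
spectral measure of $e_n$ is then $\mu^f_{\theta+n\alpha}$. We write
$H^f_{\theta,\Lambda}$ for the restriction of $H^f_\theta$ to an interval
$\Lambda\subset\ZZ$, and for an interval $I\subset\RR$ we set
\[
n_R(f,\theta,I)=\frac1R\,\#\{\text{eigenvalues of }H^f_{\theta,[0,R)}\text{ in }I\}.
\]
By the min-max principle, replacing $f$ by $f+g$ moves each ordered eigenvalue by
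at most $\|g\|_\infty$. Cutting a bond is a perturbation of rank two, and hence
\begin{equation}\label{eq:cut}
n_{mR}(f,\theta,I)\le\frac1m\sum_{i=0}^{m-1}n_R(f,\theta+iR\alpha,I)+\frac4R .
\end{equation}

\begin{lem}\label{lem:duhamel}
For $f,g\in C(\TT)$ we have
\begin{align}
|a^f_\theta(t)-a^g_{\theta'}(t)|&\le|t|\sup_n|f(\theta+n\alpha)-g(\theta'+n\alpha)|,
\label{eq:lip}\\
\frac{d}{dy}\widehat\nu_{f+yg}(t)&=it\int_\TT g(\theta)\,a^{f+yg}_\theta(t)\,d\theta .
\label{eq:der}
\end{align}
\end{lem}

\begin{proof}
The first bound follows from Duhamel's formula. Let $U_\theta(t;m,n)$ be the
matrix entries of $e^{itH_\theta^{f+yg}}$. By the same formula, the left hand
side of \eqref{eq:der} equals
\[
i\int_0^t\sum_n\int_\TT U_\theta(t-t';0,n)\,g(\theta+n\alpha)\,U_\theta(t';n,0)
\,d\theta\,dt'.
\]
After the substitution $\theta\mapsto\theta-n\alpha$ the integrand becomes
$g(\theta)U_\theta(t';0,-n)U_\theta(t-t';-n,0)$. Its sum over $n$ is
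$g(\theta)U_\theta(t;0,0)$.
\end{proof}

\begin{lem}\label{lem:top}
For every $m\ge1$ there is $\theta_0$ such that the largest eigenvalue of
$H^f_{\theta_0,[-m,m]}$ is at least $\max\Sigma_f-\frac2m$.
\end{lem}

\begin{proof}
Take a real, finitely supported unit vector $\psi$ with
$\langle\psi,H^f_0\psi\rangle\ge\max\Sigma_f-\frac1m$. Cut $\ZZ$ into blocks of
length $2m+1$. On average over the $2m+1$ ways of doing so, the quadratic form
loses at most $\frac{2}{2m+1}\sum_n|\psi(n)\psi(n+1)|\le\frac1m$. So some block
carries a vector with Rayleigh quotient at least $\max\Sigma_f-\frac2m$.
Translate this block to $[-m,m]$.
\end{proof}

\subsection{Besov spaces}

The Littlewood--Paley blocks of a measure $\nu$ are a low frequency part and the
functions $K_T*\nu$, where $T=1,2,4,\dots$ and $K_T=TK(T\,\cdot)$. Here $K$ is an
even real Schwartz function whose Fourier transform is supported in a compact
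subset of $\RR\setminus\{0\}$. For $1<p<\infty$, a finite measure belongs to
$B^s_{p,p}$ if and only if
\[
\sum_TT^{sp}\|K_T*\nu\|^p_{L^p(\RR)}<\infty,
\]
and $B^s_{2,2}=H^s$; see \cite{BCD}. By \eqref{eq:lip} the map
$f\mapsto K_T*\nu_f(E)$ is continuous on $C(\TT)$. Fatou's lemma then shows that
$\{f:\nu_f\in B^s_{p,p}\}$ is a Borel set in $C(\TT)$, and hence in
$C^\gamma(\TT)$.

\begin{lem}\label{lem:besov}
\begin{enumerate}
\item[(a)] If $\nu_f\in B^s_{p,p}$ with $1<p<\infty$, then
$N_f,L_f\in C^r_{\rm loc}$ for $0<r<s+1-\frac1p$.
\item[(b)] If $r>1$ and one of $N_f,L_f$ is in $C^r_{\rm loc}$, then
$\nu_f\in H^s$ for all $s<r-1$.
\end{enumerate}
\end{lem}

\begin{proof}
As distributions, $N_f'=\nu_f$ and $L_f'$ is a constant multiple of the Hilbert
transform of $\nu_f$. This transform is bounded on $B^s_{p,p}$, which embeds into
$B^{s-1/p}_{\infty,\infty}$. So $N_f$ and $L_f$ agree almost everywhere with
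functions in $C^r_{\rm loc}$. The function $N_f$ is continuous, hence H\"older
continuous, and then the Thouless integral is continuous too. This proves (a).

For (b), note that $N_f'$ has compact support, and that outside a compact set
$L_f'$ is smooth with all derivatives $O(1/|E|)$. The assumption therefore puts
$N_f'$ or $L_f'$ in $H^s$. Their Fourier transforms have moduli $|\widehat\nu_f|$
and $\pi|\widehat\nu_f|$.
\end{proof}

\subsection{Inequalities for independent random variables}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Rosenthal's inequality
\cite{Ros} states that for independent $Z_i\ge0$ and $p\ge1$,
\begin{equation}\label{eq:ros}
\EE\Big(\sum_iZ_i\Big)^p\le C_p\Big(\sum_i\EE Z_i\Big)^p+C_p\sum_i\EE Z_i^p .
\end{equation}
Let $\zeta=(\zeta_x)$ be a finite family of independent uniform signs. The
Efron--Stein inequality \cite{BLM} states that for a function $F$ with values in
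a Hilbert space,
\begin{equation}\label{eq:es}
\EE\|F(\zeta)-\EE F(\zeta)\|^2\le\frac14\sum_x
\EE\big\|F|_{\zeta_x=1}-F|_{\zeta_x=-1}\big\|^2 .
\end{equation}
Finally, let $S=\sum_x\zeta_xG_x$ with vectors $G_x$ in a Hilbert space, and let
$\sigma^2=\sum_x\|G_x\|^2$. Then $\EE\|S\|^4\le3\sigma^4$, so the Paley--Zygmund
inequality gives $\PP(\|S\|\ge\sigma/2)\ge\frac3{16}$. For any vector $z$, one of
$\|z\pm S\|$ is at least $\|S\|$. As $S$ is symmetric, it follows that
\begin{equation}\label{eq:pz}
\PP(\|z+S\|\ge\sigma/2)\ge\tfrac3{32}.
\end{equation}

\section{Regularity of the density of states associated to non-deterministic
fields}\label{sec:reg}

For an integer $R\ge1$ and a real $Q\ge1$, we equip $\TT$ with the translation
invariant metric
\[
d_{R,Q}(\theta,\theta')=\min_{n\in\ZZ}
\Big(\frac{|n|}R+Q\|\theta-\theta'-n\alpha\|_\TT\Big).
\]
Its balls are towers of height comparable to $R$ over intervals of length
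comparable to $1/Q$. A ball of radius $8$ has Lebesgue measure at most $272R/Q$.
We also fix a $C^\infty$ probability density $\varphi$ supported in $[-1,1]$.

\begin{defn}\label{def:lnd}
A random continuous function $w:\TT\to\RR$ is \emph{$(R,Q)$-locally
non-deterministic along orbits}, or $(R,Q)$-LND, if $|w|\le144$ and the vectors
$W(\theta)=(w(\theta+n\alpha))_{0\le n<R}$ have the following properties.
\begin{enumerate}
\item[(i)] For each $\theta$, the vector $W(\theta)$ has the law of
$W'+\xi\,(1,\dots,1)$, where $\xi$ has density $\varphi$ and is independent of
$W'$.
\item[(ii)] If two finite sets $A,A'\subset\TT$ are at $d_{R,Q}$-distance greater
than $8$, then $(W(\theta))_{\theta\in A}$ and $(W(\theta))_{\theta\in A'}$ are
independent.
\end{enumerate}
\end{defn}

Fix $\eps\in(0,1)$, and for $k\ge1$ put
\begin{equation}\label{eq:scales}
\delta_k=2^{-(1+\eps)^k},\qquad R_k=2^{\lceil(1+5\eps)(1+\eps)^k\rceil}.
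\end{equation}
Thus $\delta_{k+1}=\delta_k^{1+\eps}$ and
$\delta_k^{-1-5\eps}\le R_k\le2\delta_k^{-1-5\eps}$. Let $w_1,w_2,\dots$ be
independent, with $w_k$ being $(R_k,Q_k)$-LND for some $Q_k\ge1$. Fix
$f\in C(\TT)$ and set
\[
w=\sum_{k\ge1}\delta_kw_k,\qquad f_k=f+\sum_{j<k}\delta_jw_j,\qquad
\cF_k=\sigma(w_j:j<k).
\]
Then $\|f+w-f_k\|_\infty\lesssim\delta_k$. In this section the implicit constants
never depend on $k$, $T$, $\theta$ or the energy. For the sharp estimate we will
assume:
\begin{equation}\label{eq:dio}
\alpha\text{ is of Roth type, and }Q_k\ge\delta_k^{-\beta}
\text{ for some }\beta>(1+5\eps)(1+\eps)^2 .
\end{equation}

\begin{thm}\label{thm:reg}
For large dyadic $T$, let $k$ be the index with
$\delta_{k+1}^{-1}\le T<\delta_{k+2}^{-1}$. Then for every even $p$, every $A>0$
and every $E\in\RR$,
\begin{equation}\label{eq:crude}
T^{-1}\|K_T*\nu_{f+w}(E)\|_p\lesssim(R_k/Q_k)^{1/2}+T^{-A}.
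\end{equation}
If \eqref{eq:dio} holds and $p$ is large enough, then
\begin{equation}\label{eq:sharp}
T^{-1}\|K_T*\nu_{f+w}(E)\|_p\lesssim\delta_k^{1-\eps}(R_k/Q_k)^{1/2}+T^{-A}.
\end{equation}
\end{thm}

The extra factor in \eqref{eq:sharp} comes from the next lemma. It bounds the
number of eigenvalues that a single orbit segment can have in a short interval.
The averaging over $\xi$ in its proof is a form of Wegner's argument \cite{Weg}.

\begin{lem}\label{lem:wegner}
Assume \eqref{eq:dio} and $(1+5\eps)(1-\frac1p)\ge1$. Then
\[
M_k:=\sup_{\theta\in\TT}\ \sup_{|I|\le\delta_k}
\delta_k^{-1}\|n_{R_k}(f_k,\theta,I)\|_p\lesssim\delta_k^{-\eps}.
\]
\end{lem}

\begin{proof}
Each $M_k$ is finite, since $n_R\le1$. We will show that
\begin{equation}\label{eq:rec}
M_{k+1}\le C(M_k+1)\qquad\text{for large }k.
\end{equation}
Then $M_k$ grows at most exponentially in $k$, which suffices because
$\delta_k^{-\eps}$ grows doubly exponentially.

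Fix $\theta$ and an interval $I$ with $|I|\le\delta_{k+1}$. Let
$m=R_{k+1}/R_k$, which is an integer, and for $0\le i<m$ put
$\theta_i=\theta+iR_k\alpha$ and
\[
Z_i=n_{R_k}(f_{k+1},\theta_i,I),\qquad
Y_i=n_{R_k}\big(f_k,\theta_i,I+[-144\delta_k,144\delta_k]\big).
\]
As $R_k^{-1}\le\delta_{k+1}$, inequality \eqref{eq:cut} gives
\begin{equation}\label{eq:split}
n_{R_{k+1}}(f_{k+1},\theta,I)\le\frac1m\sum_iZ_i+4\delta_{k+1}.
\end{equation}
The variable $Y_i$ is $\cF_k$-measurable, and $\|Y_i\|_p\lesssim\delta_kM_k$.

Consider the $j$-th eigenvalue of the box at $\theta_i$. It can lie in $I$ for
the potential $f_{k+1}=f_k+\delta_kw_k$ only if, for the potential $f_k$, it is
counted by $Y_i$. By Definition~\ref{def:lnd}(i), conditionally on $\cF_k$ it is
distributed as $\delta_k\xi$ plus an independent variable. So it lies in $I$ with
conditional probability at most $\|\varphi\|_\infty\delta_{k+1}/\delta_k$. This
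proves
\begin{equation}\label{eq:ZY}
Z_i\le Y_i,\qquad
\EE[Z_i|\cF_k]\le\|\varphi\|_\infty\frac{\delta_{k+1}}{\delta_k}Y_i .
\end{equation}

Next suppose that $d_{R_k,Q_k}(\theta_i,\theta_{i'})\le8$. Then there is $n$ with
$|n|\le8R_k$ such that $l=(i-i')R_k-n$ satisfies $\|l\alpha\|_\TT\le8/Q_k$. We
have $|l|\le9R_{k+1}$, and \eqref{eq:dio} implies $R_{k+1}^{1+\eps}=o(Q_k)$. For
large $k$ the Roth condition therefore forces $l=0$, so that $|i-i'|\le8$. By
Definition~\ref{def:lnd}(ii), the $Z_i$ with $i$ in a fixed residue class modulo
$9$ are conditionally independent given $\cF_k$. We apply \eqref{eq:ros}
conditionally to each class and use \eqref{eq:ZY}:
\[
\Big\|\frac1m\sum_iZ_i\Big\|_p\lesssim\delta_{k+1}M_k+m^{-1+1/p}\delta_kM_k .
\]
Since $m\ge\frac12(\delta_k/\delta_{k+1})^{1+5\eps}$, the assumption on $p$ gives
$m^{-1+1/p}\delta_k\le2\delta_{k+1}$. Together with \eqref{eq:split} this is
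\eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Write $\delta,R,Q$ for $\delta_k,R_k,Q_k$. By the choice of $k$ we have
$\delta^{-1-\eps}\le T\le\delta^{-1-3\eps}$, and hence
\begin{equation}\label{eq:margins}
T\delta\ge T^{\eps/4},\qquad R/T\ge T^{\eps/2}.
\end{equation}
Let
\[
\Phi(x)=K(T(E-x))=\frac1{2\pi}\int\widehat K(t)e^{itT(E-x)}\,dt,
\]
so that $T^{-1}K_T*\nu_{f+w}(E)=\int\Phi\,d\nu_{f+w}$. Define
\[
X(\theta)=\frac2R\sum_{R/4\le n<3R/4}
\big\langle e_n,\Phi\big(H^{f+w}_{\theta,[0,R)}\big)e_n\big\rangle .
\]

\emph{Step 1: Reduction to a box.}
Let $B$ be a deterministic bound for $\|H^{f+w}_\theta\|$. For $n$ as in the sum
and $j\le R/8$, the moment $\langle e_n,H^je_n\rangle$ is the same for the full
operator and for its restriction. We expand $e^{-itTH}$ in a power series, for
$t$ in the support of $\widehat K$. The two values of
$\langle e_n,\Phi(H)e_n\rangle$ then differ by at most
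\[
C\sum_{j>R/8}\frac{(CBT)^j}{j!}\lesssim2^{-R/8},
\]
where we used \eqref{eq:margins}. Since Lebesgue measure is translation
invariant, \eqref{eq:dos} yields
\begin{equation}\label{eq:box}
\Big|\int\Phi\,d\nu_{f+w}-\int_\TT X(\theta)\,d\theta\Big|\lesssim T^{-A}.
\end{equation}

\emph{Step 2: The conditional expectation.}
Let $\cG=\sigma(w_j:j\ne k)$. By Definition~\ref{def:lnd}(i), conditionally on
$\cG$ the restricted operator is distributed as $H'+\delta\xi$, with $\xi$
independent of $H'$. For every real $x$,
\[
|\EE\,\Phi(x+\delta\xi)|\le\int|\widehat K(t)|\,|\widehat\varphi(T\delta t)|\,dt
\lesssim T^{-A},
\]
because $\widehat K$ vanishes near zero, $\widehat\varphi$ decays faster than any
power, and \eqref{eq:margins} holds. By the spectral theorem,
\begin{equation}\label{eq:mean}
|\EE[X(\theta)|\cG]|\lesssim T^{-A}.
\end{equation}

\emph{Step 3: The fluctuation.}
Put $\widetilde X(\theta)=X(\theta)-\EE[X(\theta)|\cG]$. As $p$ is even,
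\[
\EE\Big(\int_\TT\widetilde X\,d\theta\Big)^p
=\int_{\TT^p}\EE\prod_{i=1}^p\widetilde X(\theta_i)\,d\theta_1\cdots d\theta_p .
\]
Join two indices $i,j$ by an edge if $d_{R,Q}(\theta_i,\theta_j)\le8$. If some
index is isolated, then the expectation vanishes, by
Definition~\ref{def:lnd}(ii) and conditioning on $\cG$. Otherwise the graph has
at most $p/2$ components, so it contains a forest with $p/2$ edges. The tuples
whose graph contains a given such forest have measure at most $(272R/Q)^{p/2}$.
H\"older's inequality now gives
\begin{equation}\label{eq:fluct}
\Big\|\int_\TT\widetilde X\,d\theta\Big\|_p
\lesssim(R/Q)^{1/2}\sup_\theta\|X(\theta)\|_p .
\end{equation}

\emph{Step 4: The size of $X$.}
We always have $|X|\le\|K\|_\infty$, so \eqref{eq:box}, \eqref{eq:mean} and
\eqref{eq:fluct} prove \eqref{eq:crude}. For \eqref{eq:sharp}, note that
$|\Phi(x)|\lesssim T^{-A}$ when $|x-E|>\delta$, by \eqref{eq:margins}. Since
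$\|f+w-f_k\|_\infty\lesssim\delta$,
\[
|X(\theta)|\le\frac2R\operatorname{tr}|\Phi|\big(H^{f+w}_{\theta,[0,R)}\big)
\lesssim n_R\big(f_k,\theta,[E-C\delta,E+C\delta]\big)+T^{-A}.
\]
Lemma~\ref{lem:wegner} gives $\|X(\theta)\|_p\lesssim\delta^{1-\eps}$, and we
insert this in \eqref{eq:fluct}.
\end{proof}

\begin{cor}\label{cor:as}
Suppose that for some even $p$ the right hand side of \eqref{eq:crude}, or of
\eqref{eq:sharp} when it applies, is $O(T^{-r})$. Then almost surely
$\nu_{f+w}\in B^s_{p,p}$ for every $s<r-1$.
\end{cor}

\begin{proof}
The measure $\nu_{f+w}$ is supported in $[-B,B]$. We integrate the moment bound
over $|E|\le B+1$ and use the decay of $K$ elsewhere. This gives
$\EE\|K_T*\nu_{f+w}\|_{L^p(\RR)}^p\lesssim T^{(1-r)p}$. Multiply by $T^{sp}$ and
sum over dyadic $T$.
\end{proof}

\section{Regularizing random fields}\label{sec:fields}

\subsection{Fields built on towers}

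Let $\mathcal X\subset\TT$ be a maximal set whose points are at mutual
$d_{R,Q}$-distance greater than $1$. It is finite, because
$d_{R,Q}(\theta,\theta')\le Q\|\theta-\theta'\|_\TT$. Let
$(\xi_x)_{x\in\mathcal X}$ be independent with density $\varphi$, let
$\chi(y)=\min\{1,(3-y)_+\}$, and define
\begin{equation}\label{eq:field}
w_{R,Q}(\theta)=\sum_{x\in\mathcal X}\xi_x\,\chi\big(d_{R,Q}(\theta,x)\big).
\end{equation}

\begin{prop}\label{prop:field}
The field \eqref{eq:field} is $(R,Q)$-LND, and its Lipschitz constant is at most
$288Q$.
\end{prop}

\begin{proof}
Write $d=d_{R,Q}$. A point within distance $3$ of $\theta$ has the form
$\theta+n\alpha+y$ with $(n,y)\in[-3R,3R]\times[-3/Q,3/Q]$. Divide this rectangle
into $144$ rectangles with sides $R/2$ and $1/(2Q)$. Two points that come from
the same small rectangle are at distance at most $1$. So for each $\theta$ at
most $144$ terms of \eqref{eq:field} are non-zero. This gives $|w_{R,Q}|\le144$
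and the Lipschitz bound.

Given $\theta$, maximality provides $x_0\in\mathcal X$ with $d(\theta,x_0)\le1$.
For $0\le n<R$ we have $d(\theta+n\alpha,x_0)\le2$, so the coefficient of
$\xi_{x_0}$ in $w_{R,Q}(\theta+n\alpha)$ equals $1$. This is property (i) with
$\xi=\xi_{x_0}$. Finally, $W(\theta)$ involves only those $\xi_x$ with
$d(\theta,x)\le4$, which implies (ii).
\end{proof}

\subsection{H\"older continuous and infinitely regularizing fields}

\begin{cor}\label{cor:holder}
Let $\gamma\in(0,1)$. Let $s<r_*-1$ if $\alpha$ is of Roth type, and $s<r_*-2$
otherwise. There is a random $w$ with compactly supported law in $C^\gamma(\TT)$
such that for every $f\in C(\TT)$ and all large even $p$, almost surely
$\nu_{f+w}\in B^s_{p,p}$.
\end{cor}

\begin{proof}
Take $Q_k=\delta_k^{-(1-\eps)/\gamma}$ and independent fields $w_k=w_{R_k,Q_k}$.
By Proposition~\ref{prop:field},
$\|\delta_kw_k\|_{C^\gamma}\lesssim\delta_kQ_k^\gamma=\delta_k^\eps$. So the
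series for $w$ converges in $C^\gamma$, uniformly in the variables $\xi_x$. Hence
$w$ takes values in a continuous image of a product of compact intervals.

Since $\gamma<1$, the condition on $Q_k$ in \eqref{eq:dio} holds for small
$\eps$. Moreover
\[
(R_k/Q_k)^{1/2}\lesssim\delta_k^{\frac{1-\eps}{2\gamma}-\frac{1+5\eps}2},\qquad
\delta_k\le T^{-(1+\eps)^{-2}},
\]
and the first exponent tends to $r_*-1>0$ as $\eps\to0$. So for small $\eps$,
Corollary~\ref{cor:as} applies with $r$ as close as we wish to $r_*$ in the case
of \eqref{eq:sharp}, and to $r_*-1$ in the case of \eqref{eq:crude}.
\end{proof}

The next field plays the role of the infinitely regularizing paths of \cite{HP}.

\begin{cor}\label{cor:smooth}
For every irrational $\alpha$ there is a random $w$ with compactly supported law
in $C(\TT)$ such that for every $f\in C(\TT)$, almost surely $\nu_{f+w}\in H^s$
for all $s$.
\end{cor}

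\begin{proof}
Take $\eps=\frac12$ and $Q_k=\delta_k^{-k}$. The series for $w$ converges
uniformly, and the right hand side of \eqref{eq:crude} is $O(T^{-r})$ for every
$r$. Apply Corollary~\ref{cor:as} with $p=2$.
\end{proof}

\section{Perturbations that limit the regularity}\label{sec:lower}

In this section $\alpha$ is an arbitrary irrational number.

\begin{thm}\label{thm:lower}
Let $\gamma\in(0,1)$ and $s>r_*-1$. There is a random $u$ with compactly
supported law in $C^\gamma(\TT)$ such that for every $f\in C^\gamma(\TT)$, almost
surely $\nu_{f+u}\notin H^s$.
\end{thm}

The perturbation acts in two stages, which are repeated along a sparse sequence
of scales. A slowly varying well traps a state near the top of the spectrum, so
that $a_\theta(t)$ decays very little up to a large time $T$. Fine noise then
produces fluctuations of $\widehat\nu$ of size about $T^{-1/(2\gamma)}$.

Since $1+2s>1/\gamma$, we can fix $\gamma'\in(\gamma,1)$ and then $D\ge2$ such
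that
\begin{equation}\label{eq:D}
D\Big(3+2s-\frac{1+2\gamma'}\gamma\Big)>3+2s+\frac6\gamma .
\end{equation}
To a continued fraction denominator $q$ of $\alpha$ we associate
\begin{equation}\label{eq:par}
\begin{gathered}
P=\|q\alpha\|_\TT^{-1},\qquad\rho=P^{-5/\gamma},\qquad T=\rho^{-D},\qquad
Q=\lceil(T\rho^{-2})^{1/\gamma}\rceil,\\
b=q^{-\gamma'},\qquad\eta=Q^{-\gamma'},\qquad J=[\rho T/4,T].
\end{gathered}
\end{equation}
We have $P>q$, and hence $b\ge P^{-\gamma'}$. Also $T\eta\le TQ^{-\gamma}\le\rho^2$.

\subsection{Trapping}

For $l\in\{0,\dots,99\}$ let $\tau_l(\theta)=b\cos2\pi(q\theta+\frac l{100})$.

\begin{lem}\label{lem:trap}
Let $\|V\|_{C^\gamma}\le C_0$ and let $q$ be large in terms of $C_0$. For at
least one $l$, the function $g=V+\tau_l$ satisfies
\begin{equation}\label{eq:return}
\frac1T\int_0^T\int_\TT|a^g_\theta(t)|^2\,d\theta\,dt\ge\rho .
\end{equation}
\end{lem}

\begin{proof}
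Let $E_*=\max\Sigma_V$ and $m=\lfloor P/100\rfloor$, and take $\theta_0$ from
Lemma~\ref{lem:top} applied to $V$. Choose $l$ with
$\|q\theta_0+\frac l{100}\|_\TT\le\frac1{200}$. Let $h=P^{-2/\gamma}$ and fix
$\theta$ with $|\theta-\theta_0|\le h$. Since $qh\le1/P$, we can write
\[
\tau_l(\theta+n\alpha)=b\cos2\pi(y\pm n/P)\qquad\text{with }|y|\le\tfrac1{100}.
\]
This is at least $0.99\,b$ for $|n|\le m$, and at most $0$ for
$0.3P\le|n|\le P/2$. Let $\Lambda=\{|n|\le P/2\}$. Let $E$ be the largest
eigenvalue of $H^g_{\theta,\Lambda}$, with a real unit eigenvector $\psi$. For
large $q$,
\[
E\ge E_*-\frac2m-C_0P^{-2}+0.99\,b\ge E_*+\frac b2 .
\]

We show by an Agmon estimate that $\psi$ is tiny at the ends of $\Lambda$. Put
$\kappa=\sqrt b/4$ and $\omega(n)=e^{\kappa(|n|-0.3P)_+}-1$. On the support of
$\omega\psi$ the well is non-positive, so
$\langle\omega\psi,H^g_{\theta,\Lambda}\omega\psi\rangle\le E_*\|\omega\psi\|^2$.
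We also have
\[
(\omega(n+1)-\omega(n))^2\le2\kappa^2(\omega(n)+1)(\omega(n+1)+1).
\]
Using the eigenvalue equation, we obtain
\begin{align*}
\frac b2\|\omega\psi\|^2
&\le\langle\omega\psi,(E-H^g_{\theta,\Lambda})\omega\psi\rangle
=\sum_n\psi(n)\psi(n+1)\big(\omega(n+1)-\omega(n)\big)^2\\
&\le2\kappa^2\|(\omega+1)\psi\|^2\le\frac b4\big(\|\omega\psi\|^2+1\big).
\end{align*}
Hence $\|\omega\psi\|\le1$. Extend $\psi$ by zero to $\ZZ$. As
$\kappa P\ge\sqrt P/4$ and $T$ is a fixed power of $P$, for large $q$ we get
\[
\|(H^g_\theta-E)\psi\|\le Ce^{-\sqrt P/20}\le\frac1{2T}.
\]

Let $\Pi$ be the spectral projection of $H^g_\theta$ onto
$I=[E-\frac1T,E+\frac1T]$. Then $\|(1-\Pi)\psi\|\le\frac12$, and by the
Cauchy--Schwarz inequality
\begin{equation}\label{eq:mass}
\frac34\le\|\Pi\psi\|^2\le\sum_{n\in\Lambda}\|\Pi e_n\|^2
=\sum_{n\in\Lambda}\mu^g_{\theta+n\alpha}(I).
\end{equation}
For any probability measure $\mu$, integration against the Fej\'er kernel gives
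\[
\frac12\mu(I)^2\le\iint\Big(\frac{\sin(T(x-x')/2)}{T(x-x')/2}\Big)^2\mu(dx)\mu(dx')
\le\frac2T\int_0^T|\widehat\mu(t)|^2\,dt .
\]
Put $A(\theta)=\frac1T\int_0^T|a^g_\theta(t)|^2dt$. Since $\#\Lambda\le2P$, it
follows from \eqref{eq:mass} that $\sum_{n\in\Lambda}A(\theta+n\alpha)\ge c/P$.
Integrating over $|\theta-\theta_0|\le h$ yields
$\int_\TT A\ge chP^{-2}=cP^{-2-2/\gamma}$. This exceeds $\rho$ for large $q$.
\end{proof}

\subsection{Fluctuations}

For $x\in\{0,\dots,Q-1\}$ let $\beta_x$ be the tent function of height $1$ on the
cell $[\frac xQ,\frac{x+1}Q]$, so that $\int\beta_x=\frac1{2Q}$. With independent
uniform signs $\zeta_x$, set $v_\zeta=\eta\sum_x\zeta_x\beta_x$.

\begin{lem}\label{lem:fluct}
There is an absolute constant $c_1>0$ with the following property. Suppose that
$\|g\|_{C^\gamma}\le C_0$, that $g$ satisfies \eqref{eq:return}, and that $q$ is
large in terms of $C_0$. Then with probability at least $\frac1{20}$,
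\begin{equation}\label{eq:large}
\|\widehat\nu_{g+v_\zeta}\|_{L^2(J)}^2\ge c_1\eta^2\rho^3T^3Q^{-1}.
\end{equation}
\end{lem}

\begin{proof}
For $\zeta\in[-1,1]^Q$ we write, in $L^2(J)$,
\[
\widehat\nu_{g+v_\zeta}=\sum_x\zeta_xG_x+F(\zeta),\qquad
G_x(t)=it\eta\int_\TT\beta_x(\theta)a^g_\theta(t)\,d\theta .
\]

We first bound $\sigma^2=\sum_x\|G_x\|^2_{L^2(J)}$ from below. By
\eqref{eq:lip}, for $t\le T$ the function $\theta\mapsto a^g_\theta(t)$
oscillates by at most $C_0TQ^{-\gamma}\le C_0\rho^2$ on each cell. So for every
$\theta$ in the cell $x$,
\[
\Big|\int_\TT\beta_x(\theta')a^g_{\theta'}(t)\,d\theta'\Big|^2
\ge\frac1{4Q^2}\Big(\frac12|a^g_\theta(t)|^2-C_0^2\rho^4\Big).
\]
Since $|a^g_\theta|\le1$, \eqref{eq:return} implies
$\int_J\int_\TT|a^g_\theta(t)|^2d\theta\,dt\ge\frac34\rho T$. We average over the
cell, sum over $x$ and use $t\ge\rho T/4$ on $J$. For large $q$ this gives
\begin{equation}\label{eq:sigma}
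\sigma^2\ge\eta^2\Big(\frac{\rho T}4\Big)^2\frac1{4Q}
\Big(\frac38\rho T-C_0^2\rho^4T\Big)\ge c\,\eta^2\rho^3T^3Q^{-1}.
\end{equation}

For the remainder, \eqref{eq:der} and \eqref{eq:lip} show that
\[
|\partial_{\zeta_x}F(\zeta)(t)|
=\Big|t\eta\int_\TT\beta_x(\theta)
\big(a^{g+v_\zeta}_\theta(t)-a^g_\theta(t)\big)d\theta\Big|\le\frac{T^2\eta^2}Q .
\]
By \eqref{eq:es}, \eqref{eq:sigma} and $T\eta\le\rho^2$,
\[
\EE\|F-\EE F\|^2_{L^2(J)}\le T^5\eta^4Q^{-1}\lesssim\rho\,\sigma^2 .
\]
So $\|F-\EE F\|_{L^2(J)}\le\sigma/4$ with probability $1-O(\rho)$. Now apply
\eqref{eq:pz} with $z=\EE F$. We find that
$\|\widehat\nu_{g+v_\zeta}\|_{L^2(J)}\ge\sigma/4$ with probability at least
$\frac3{32}-O(\rho)\ge\frac1{20}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose denominators $q_1<q_2<\cdots$ of $\alpha$, not necessarily consecutive,
and attach the index $j$ to the quantities \eqref{eq:par} that belong to $q_j$.
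At scale $j$ let $u_j=\tau_l+v_\zeta$, where $l$ is uniform in $\{0,\dots,99\}$
and all random variables are independent. We have
$\|u_j\|_{C^\gamma}\lesssim q_j^{\gamma-\gamma'}$. We let $q_j$ grow so fast that
these bounds are summable and that, for all values of the random variables,
\begin{equation}\label{eq:tail}
\sum_{i>j}\|u_i\|_\infty\le Q_j^{-4}.
\end{equation}
Then $u=\sum_ju_j$ has compactly supported law in $C^\gamma(\TT)$.

Fix $f\in C^\gamma(\TT)$. All partial sums of $f+u$, with or without the last
term $v_\zeta$, are bounded in $C^\gamma$ by one deterministic constant $C_0$.
Let $\mathcal E_j$ be the event that \eqref{eq:large} holds at scale $j$, with
$f+u_1+\dots+u_j$ in the place of $g+v_\zeta$. For large $j$,
Lemmas~\ref{lem:trap} and~\ref{lem:fluct} give
\[
\PP(\mathcal E_j\,|\,u_1,\dots,u_{j-1})\ge\tfrac1{2000}.
\]
By L\'evy's conditional Borel--Cantelli lemma, infinitely many $\mathcal E_j$
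occur almost surely.

Suppose that $\mathcal E_j$ occurs, and drop the index $j$ from the parameters.
By \eqref{eq:lip} and \eqref{eq:tail}, adding the remaining $u_i$ changes
$\widehat\nu$ by at most $T^{3/2}Q^{-4}$ in $L^2(J)$. Since $\eta,\rho\ge1/Q$,
this is negligible compared with $\eta\rho^{3/2}T^{3/2}Q^{-1/2}$. Therefore
\[
\int_Jt^{2s}|\widehat\nu_{f+u}(t)|^2dt
\gtrsim(\rho T)^{3+2s}Q^{-1-2\gamma'}
\gtrsim\rho^{3+2s+6/\gamma}\,T^{3+2s-(1+2\gamma')/\gamma}.
\]
As $T=\rho^{-D}$, the right hand side tends to infinity with $j$, by
\eqref{eq:D}. Hence $\nu_{f+u}\notin H^s$ almost surely.
\end{proof}

\section{Prevalence, interior of the spectrum and the Lipschitz threshold}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r<r_*$. Choose $s<r_*-1$ and a large even $p$ with $s+1-\frac1p>r$. By
Corollary~\ref{cor:holder}, the Borel set
$\{f\in C^\gamma:\nu_f\in B^s_{p,p}\}$ is prevalent. On this set
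$N_f,L_f\in C^r_{\rm loc}$, by Lemma~\ref{lem:besov}(a). Intersecting over a
sequence $r\uparrow r_*$ proves (i).

By Theorem~\ref{thm:lower}, the Borel set $\{f\in C^\gamma:\nu_f\notin H^s\}$ is
prevalent for each $s>r_*-1$. We intersect over a sequence $s\downarrow r_*-1$
and apply Lemma~\ref{lem:besov}(b). This proves (ii).

Finally, $r_*>1$, so (i) implies that $\nu_f$ has the continuous density $N_f'$.
Its support $\Sigma_f$ is then the closure of the open set $\{N_f'>0\}$, which is
(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Part (a) follows in the same way from Corollary~\ref{cor:smooth}. For (b), the
proof of (ii) above used no condition on $\alpha$. The proof of (i) goes through
with $r_*-1$ in the place of $r_*$, by the second case of
Corollary~\ref{cor:holder}. If $\gamma<\frac13$, then $r_*-1>1$, and (iii)
follows as before.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
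Let $E_*=\max\Sigma_f$. Let $q<q'$ be large consecutive continued fraction
denominators of $\alpha$, and let $P=\|q\alpha\|_\TT^{-1}$. Then $q'>P/2$, and
$\|j\alpha\|_\TT\ge1/P$ for $0<j<q'$. Put $m=\lfloor P/8\rfloor$, take $\theta_0$
from Lemma~\ref{lem:top}, and let $\Theta$ be the interval of length
$\frac1{2P}$ centered at $\theta_0$. Since $f$ is Lipschitz, for every
$\theta\in\Theta$ there is a unit vector supported in $[-m,m]$ on which the
quadratic form of $H^f_\theta$ is at least $E_*-C/P$.

An orbit of the rotation visits $\Theta$ with frequency $\frac1{2P}$, and two
visits are at least $q'\ge2m+2$ steps apart. The corresponding translated vectors
have disjoint supports which are not adjacent. So the quadratic form is at least
$E_*-C/P$ on all unit vectors in their span. By the min-max principle in long
boxes,
\[
N_f(E_*)-N_f(E_*-C/P)\ge\frac1{2P}.
\]
Letting $q\to\infty$, we see that the left difference quotients of $N_f$ at $E_*$
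do not tend to zero. But $N_f$ is constant to the right of $E_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} A.~Avila, J.~Bochi and D.~Damanik, \emph{Cantor spectrum for
Schr\"odinger operators with potentials arising from generalized skew-shifts},
Duke Math. J. 146 (2009).

\bibitem{AD} A.~Avila and D.~Damanik, \emph{Dense phenomena for ergodic
Schr\"odinger operators: I. Spectrum, integrated density of states, and Lyapunov
exponent}, arXiv:2506.14259.

\bibitem{AJ} A.~Avila and S.~Jitomirskaya, \emph{The Ten Martini Problem}, Ann.
of Math. 170 (2009).

\bibitem{AS} J.~Avron and B.~Simon, \emph{Almost periodic Schr\"odinger operators
II. The integrated density of states}, Duke Math. J. 50 (1983).

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier Analysis and
Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{Ber} S.~M.~Berman, \emph{Local nondeterminism and local times of
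Gaussian processes}, Indiana Univ. Math. J. 23 (1973).

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration
Inequalities}, Oxford University Press, 2013.

\bibitem{CG} R.~Catellier and M.~Gubinelli, \emph{Averaging along irregular
curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).

\bibitem{Chu} V.~Chulaevsky, \emph{Anderson localization for generic
deterministic operators}, J. Funct. Anal. 262 (2012).

\bibitem{CS} W.~Craig and B.~Simon, \emph{Subharmonicity of the Lyaponov index},
Duke Math. J. 50 (1983).

\bibitem{Dam} D.~Damanik, \emph{Schr\"odinger operators with dynamically defined
potentials}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{DF} D.~Damanik and J.~Fillman, \emph{Limit-periodic Schr\"odinger
operators with Lipschitz continuous IDS}, arXiv:1801.01867.

\bibitem{DG} D.~Damanik and A.~Gorodetski, \emph{An extension of the
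Kunz--Souillard approach to localization in one dimension and applications to
almost-periodic Schr\"odinger operators}, Adv. Math. 297 (2016).

\bibitem{GG} L.~Galeati and M.~Gubinelli, \emph{Prevalence of
$\rho$-irregularity and related properties}, Ann. Inst. Henri Poincar\'e Probab.
Stat. 60 (2024).

\bibitem{GJY} L.~Ge, S.~Jitomirskaya and J.~You, \emph{The robust Ten Martini
Problem}, arXiv:2609.15812.

\bibitem{GS01} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations and
averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

\bibitem{GS11} M.~Goldstein and W.~Schlag, \emph{On resonances and the formation
of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math.
173 (2011).

\bibitem{HSY} R.~Han, W.~Schlag and F.~Yang, \emph{Cantor spectrum at a fixed
Diophantine frequency}, arXiv:2611.31904.

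\bibitem{HP} F.~A.~Harang and N.~Perkowski, \emph{$C^\infty$-regularization of
ODEs perturbed by noise}, Stoch. Dyn. 21 (2021).

\bibitem{HSYo} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke, \emph{Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull.
Amer. Math. Soc. 27 (1992).

\bibitem{Ros} H.~P.~Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by
sequences of independent random variables}, Israel J. Math. 8 (1970).

\bibitem{Sim} B.~Simon, \emph{Almost periodic Schr\"odinger operators: a review},
Adv. in Appl. Math. 3 (1982).

\bibitem{WY} X.~Wang and J.~You, \emph{Admissible Fourier lengths, KAM
reducibility, and spectral applications}, arXiv:2609.11025.

\bibitem{Weg} F.~Wegner, \emph{Bounds on the density of states in disordered
systems}, Z. Phys. B 44 (1981).

\end{thebibliography}

\end{document}
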